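\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\Hd}{{\dot H^{1/2}}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\ep}{\epsilon}

\title[The log-log law for the half-wave equation]{The log-log law for the mass-critical half-wave equation with negative energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the blow-up rate of negative-energy solutions to
\[
i\partial_tu=|D|u-|u|^2u,\qquad x\in\R,
\]
whose mass is close to that of the ground state $Q$. With no symmetry assumption, every such $H^{1/2}$ solution blows up at a finite time $T$, and
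\[
\|u(t)\|_\Hd^2=(1+o(1))\,\frac{\|Q\|_{L^2}^2}{2\pi}\,\frac{\log|\log(T-t)|}{T-t}\qquad\text{as }t\uparrow T.
\]
We also find the next two terms of the expansion. Finite-time blow-up (Park) and a log-log upper bound (Kim--Kwon--Park) were known for even data.

Both improvements come from continuing the profiles to the complex plane. The ground state turns out to be a conformal map on a quadrant, and this gives the coercivity of the virial form on odd functions. Its jump across the imaginary axis determines the exponentially small radiation of the self-similar profile, and this gives the rate.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about singularity formation for the \emph{focusing cubic half-wave equation on the line},
\begin{equation}\tag{HW}\label{HW}
i\partial_tu=|D|u-|u|^2u,\qquad u(0)=u_0\in H^{1/2}(\R),
\end{equation}
where $\widehat{|D|f}=|\xi|\widehat f$. Like the quintic NLS on the line, \eqref{HW} is $L^2$-critical. For NLS, Merle and Rapha\"el \cite{MR1,MR2,MR3} showed that negative energy and slightly supercritical mass force blow-up according to the log-log law. We prove the corresponding statement for \eqref{HW}.

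\subsection{Symmetries and solitons}
The flow commutes with translations, phase rotations and the scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$. It conserves
\[
M(u)=\|u\|_{L^2}^2,\qquad E(u)=\tfrac12\|u\|_\Hd^2-\tfrac14\|u\|_{L^4}^4 .
\]
The ground state $Q$ is the positive even optimizer of the Gagliardo--Nirenberg inequality that solves $|D|Q+Q=Q^3$. It is unique and nondegenerate by Frank--Lenzmann \cite{FL}. Negative energy is possible only when $M(u)>M(Q)$.

\subsection{Previous results}
Blow-up solutions with $\|u(t)\|_\Hd\sim(T-t)^{-1}$ were constructed at the mass $M(Q)$ by Krieger, Lenzmann and Rapha\"el \cite{KLR}, and slightly above it by Kim, Kwon and Park \cite{KKP1}. For \emph{even} data with negative energy and mass near $M(Q)$, Park \cite{P} proved finite-time blow-up with
\[
\|u(t)\|_\Hd^2\lesssim \frac{|\log(T-t)|^{1/2}}{T-t}.
\]
Under the same hypotheses, Kim, Kwon and Park \cite{KKP2} replaced the numerator by $\log|\log(T-t)|$, and they record the conjecture that this is sharp. Both papers leave open the case of data that are not even. Negative-energy blow-up for other mass-critical fractional equations was obtained by Lan \cite{Lan}, for dispersion of order close to two, and by Nguyen--Dinh \cite{ND}, for radial data in higher dimensions and order between one and two. These results do not cover \eqref{HW}.

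\subsection{Main results}
Our first theorem removes the symmetry assumption and gives the exact rate.

\begin{theorem}\label{thm:main}
There are universal constants $\alpha^*>0$ and $c_*\in\R$ such that the following holds. If $u_0\in H^{1/2}(\R)$ satisfies
\[
M(u_0)<M(Q)+\alpha^*,\qquad E_0:=E(u_0)<0,
\]
then the solution of \eqref{HW} blows up at a finite time $T>0$, and as $t\uparrow T$,
\begin{equation}\label{eq:law}
\frac{2\pi(T-t)}{\|Q\|_{L^2}^2}\,\|u(t)\|_\Hd^2=\log|\log(T-t)|+4\log\log|\log(T-t)|+c_*+o(1).
\end{equation}
Moreover, let $\lambda_*(t)=2\pi(T-t)/\log|\log(T-t)|$. There are $x_*\in\R$ and $\gamma(t)\in\R$ such that $e^{-i\gamma(t)}\lambda_*^{1/2}u(t,x_*+\lambda_*\,\cdot)\to Q$ in $\Hd\cap L^4$.
\end{theorem}

To state the spectral ingredient, put
\[
\Lambda=\tfrac12+y\partial_y,\qquad L_+=|D|+1-3Q^2,\qquad L_-=|D|+1-Q^2,
\]
and let $(f,g)=\Re\int f\bar g$ and $\|f\|_{\mathcal H}^2=\|f\|_\Hd^2+\|\jy^{-2}f\|_{L^2}^2$. For $\ep=\ep_1+i\ep_2$, the virial form of \cite{P} is
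\[
\mathbf H(\ep)=\|\ep\|_\Hd^2+\int yQQ'\,(6\ep_1^2+2\ep_2^2).
\]
Modulating the position of the soliton changes it into
\[
\widetilde{\mathbf H}(\ep)=\mathbf H(\ep)+\frac{2\,(\ep_2,L_-Q')\,(\ep_2,(\Lambda Q)')}{\|Q'\|_{L^2}^2}.
\]

\begin{theorem}[Coercivity without symmetry]\label{thm:coer}
There are $c,C>0$ such that every $\ep\in\Hd\cap L^4$ with $(\ep,Q')=0$ satisfies
\[
\widetilde{\mathbf H}(\ep)\ge c\|\ep\|_{\mathcal H}^2-C\big[(\ep,Q)^2+(\ep,\Lambda Q)^2+(\ep,i\Lambda Q)^2+(\ep,i\Lambda^2Q)^2\big].
\]
\end{theorem}

For even $\ep$ this is Park's theorem, which we use and do not reprove. The odd part is new. It takes the place of the odd estimate proposed in \cite{P}, which has a different orthogonality condition.

\begin{remark}[Method and novelties]
The modulation scheme and the local virial inequality are due to Merle--Rapha\"el, and were adapted to \eqref{HW} in \cite{P,KKP2}. The polynomial approximate profile is the one of \cite{KLR,KKP2}. Three points are new.

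\emph{The ground state as a conformal map.} We show that $Q$ is a Stieltjes function of $y^2$ and is univalent in a quadrant. The reduction of the nonlocal equation to a complex ODE is inspired by the work of Amick--Toland \cite{AT} on the Benjamin--Ono soliton. Odd coercivity then follows by conformal transplantation, a classical device for Steklov problems \cite{W}. We need only two numerical bounds on $Q$, both certified in \cite{P}, and no further computer assistance.

\emph{The radiation.} We construct a self-similar profile with an outgoing tail and compute the size of the tail. For NLS, such profiles appear in \cite{MR3,MRS,BMR}. As in \cite{KS}, the exponentially small term is read off from the difference of two solutions of one complex ODE.

\emph{Damping of the remainder.} A localized energy drives the remainder far below the size of the tail. The use of the outgoing mass flux comes from \cite{MR3}. Related functionals and weights appear in \cite{MMR,KM}.
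\end{remark}

\begin{remark}[Comparison with mass-critical NLS]
In the NLS log-log regime \cite{Pe,MR3}, the exponentially small flux reflects the exponential decay of the soliton. Here $Q$ decays only like $y^{-2}$. The exponential scale is carried instead by $\Im Q(it)\approx-Se^{-t}$, and the lower bound on the rate depends on the fact that $S\ne0$. This is not automatic: the analogous constant vanishes for the Benjamin--Ono soliton, which is rational.
\end{remark}

\subsection{Strategy of the proof}
\mbox{}

\noindent\textbf{1. Blow-up dynamics.}
We decompose the solution around a profile $Q_b\notin L^2$ with energy $-\Gamma(b)$, where $\Gamma(b)\approx4S^2b^{-1}e^{-2\pi/b}$. The local virial inequality provides one time at which $b>0$ and the remainder $\ep$ is smaller than a high power of $b$. From then on the localized energy decays until $\|\ep\|_{\mathcal H}\lesssim b^{-9}\Gamma$. Terms quadratic in $\ep$ are then negligible, and the virial identity becomes $e_1b_s\approx-\Gamma(b)$ with a constant $e_1>0$. Integration gives \eqref{eq:law}.

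\noindent\textbf{2. Complex continuation.}
For any $f$, the function $if'-|D|f$ has only positive frequencies, so it extends to the upper half-plane. There the equations for $Q$ and $Q_b$ are first-order ODEs with a known holomorphic source. We obtain Theorem \ref{thm:coer} and the asymptotics of $\Gamma$ from these ODEs.

\subsection{Organization of the paper}
Section \ref{sec:prelim} lists the known results that we use. Part \ref{part:dyn} proves Theorem \ref{thm:main} from Theorem \ref{thm:coer} and Proposition \ref{prop:profile}. These two statements are proved in Parts \ref{part:coer} and \ref{part:prof}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and function spaces}
We write $\widehat f(\xi)=\int e^{-iy\xi}f\,dy$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\mathcal Y=\Hd\cap L^4$. With $F(f)=|f|^2f$, we have $E'(f)=|D|f-F(f)$ and $E''(f)=|D|-F'(f)$. If $\mathcal A=a_1\Lambda+ia_2+a_3\partial_y$ with real $a_j$, the symmetries give
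\begin{equation}\label{eq:sym}
(E'(f),\mathcal Af)=a_1E(f),\qquad E''(f)\mathcal Af=\mathcal AE'(f)+a_1E'(f).
\end{equation}
By the embedding $\Hd\subset\mathrm{BMO}$,
\begin{equation}\label{eq:hardy}
\int_{|y|\le R}|f|^2\lesssim R\log^2R\,\|f\|_{\mathcal H}^2\quad(R\ge2),\qquad
\|\jy^{-a}f\|_2\lesssim_a\|f\|_{\mathcal H}\quad(a>\tfrac12),
\end{equation}
and $\|f\|_{\mathcal H}\sim\|f\|_\Hd$ for odd $f$. Splitting at frequency $\nu$ gives $\|f\|_4\lesssim\nu^{1/4}\|f\|_{L^{2,\infty}}+\nu^{-1/4}\|f\|_\Hd$. Hence
\begin{equation}\label{eq:GN}
\|f\|_4^2\lesssim\|f\|_{L^{2,\infty}}\|f\|_\Hd .
\end{equation}
For $0\le\alpha<\frac23$ and $k\ge2$, let $X^\alpha_k\subset\mathcal Y$ be the space with norm
\[
\|f\|_{X^\alpha_k}=\big\|\max(|\xi|^\alpha,|\xi|^k)\widehat f\,\big\|_\infty .
\]
The reciprocal of the weight lies in $L^1\cap L^{3/2}$, so Young's inequality gives
\begin{equation}\label{eq:tri}
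\|f_1f_2\bar f_3\|_{X^0_k}\lesssim\|f_1\|_{X^\alpha_k}\|f_2\|_{X^\alpha_k}\|f_3\|_{X^\alpha_k}.
\end{equation}
Finally, $\mathcal C$ is the algebra of smooth even functions with $|f^{(j)}|\lesssim_j\jy^{-2-j}$ for all $j\ge0$.

\subsection{Local Cauchy theory}
By \cite[Theorem D.1]{KLR}, \eqref{HW} has a unique maximal solution $u\in C([0,T);H^{1/2})$. It conserves $M$ and $E$, and $\|u(t)\|_{H^{1/2}}\to\infty$ if $T<\infty$.

\subsection{The ground state and linearized facts}
The following facts are in \cite{FL,KLR}. The function $Q$ lies in every $H^k$, decreases strictly on $(0,\infty)$, and satisfies $Q\lesssim\jy^{-2}$ and $\|Q\|_\Hd=\|Q\|_2$. One has $\ker L_+=\R Q'$, $\ker L_-=\R Q$ and $L_+\Lambda Q=-Q$. Also $L_-\ge0$, and $L_+\ge0$ on $Q^\perp$. It follows that
\begin{equation}\label{eq:Lpos}
((E''(Q)+1)f,f)>0\quad\text{if }0\ne f\in H^{1/2}\text{ and }f\perp Q,\ \Lambda Q,\ Q',\ i\Lambda^2Q .
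\end{equation}

\begin{lemma}\label{lem:symbol}
We have $Q\in\mathcal C$ and $|D|\mathcal C\subset\mathcal C$. If $f\in H^1$ is even and $L_+f$ or $L_-f$ lies in $\mathcal C$, then $f\in\mathcal C$.
\end{lemma}

\begin{proof}
The kernel $G(y)=\frac1\pi\int_0^\infty\frac{\tau e^{-\tau}}{\tau^2+y^2}d\tau$ of $(|D|+1)^{-1}$ is integrable, and $|G^{(j)}|\lesssim|y|^{-2-j}$. For $m\ge2$, define $\mathcal C_m$ by the bounds $|f^{(j)}|\lesssim_j\jy^{-\min(m,2+j)}$. To estimate $G*f$ at a large $y$, split $f(z)$ smoothly at $|z|\approx|y|/2$. Put the derivatives on $G$ in the inner part and on $f$ in the outer part. This shows that $G*\mathcal C_m\subset\mathcal C_m$. The same splitting gives $|D|\mathcal C\subset\mathcal C$.

By interpolation $Q^3\in\mathcal C_2$, and a product of three elements of $\mathcal C_m$ lies in $\mathcal C_{m+1}$. Now iterate $Q=G*Q^3$, and then $f=G*(L_\pm f+(2\pm1)Q^2f)$.
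\end{proof}

The next statement contains all the computer-assisted input.

\begin{theorem}[Park \cite{P}]\label{thm:park}
The inequality of Theorem \ref{thm:coer} holds for even $\ep\in H^{1/2}$. Moreover,
\begin{equation}\label{eq:numbers}
q:=Q(0)\le1.9,\qquad\int y^2Q^3\le0.301 .
\end{equation}
\end{theorem}

The first assertion is \cite[Theorem 1.2]{P}, and it extends to $\mathcal Y$ by density. For \eqref{eq:numbers}, \cite[Propositions 9.1, 16.1, 16.3 and Lemma 10.2]{P} provide a function $\mathfrak g$ with
\[
\|Q-\mathfrak g\|_\infty<10^{-12},\qquad 0<\mathfrak g,\,Q\le1.891\jy^{-2},\qquad\int y^2\mathfrak g^3\le0.3004 .
\]
In particular $\int y^2|Q^3-\mathfrak g^3|<10^{-10}$.

\part{Blow-up dynamics}\label{part:dyn}

\section{Modulation analysis and the log-log law}
In this section we assume Theorem \ref{thm:coer} and the following proposition. Set $W=\jy^{-4}$.

\begin{proposition}[Radiating profile]\label{prop:profile}
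There are real functions $R_1,\dots,R_{102}\in\mathcal C$ with $L_-R_1=\Lambda Q$, and for small $|b|$ there are $\sigma_b\in\R$ and even functions
\[
Q_b=P_b+\zeta_b,\qquad P_b=Q+\sum_{j=1}^{102}(ib)^jR_j,\qquad Q_{-b}=\overline{Q_b},
\]
with the following properties.

\textup{(i)} The error $\Psi_b=E'(P_b)+P_b-ib\Lambda P_b$ is $b^{103}$ times a polynomial in $b$ with coefficients in $\mathcal C$, and
\begin{equation}\label{eq:Qb}
E'(Q_b)+Q_b-ib\Lambda Q_b=-i\sigma_bW .
\end{equation}

\textup{(ii)} The map $b\mapsto\zeta_b\in X^{3/5}_6$ is Lipschitz, with local constant $O(b^{100})$. Also $\|\Lambda^j\zeta_b\|_{X^{1/2}_5}\lesssim b^{100}$ for $j\le2$, and
\begin{equation}\label{eq:zeta}
|\zeta_b|+\jy\big(|\zeta_b'|+||D|\zeta_b|\big)\lesssim b^{100}\jy^{-1/2}.
\end{equation}

\textup{(iii)} There is a constant $S>0$ such that, as $b\to0$,
\begin{equation}\label{eq:Gamma}
\Gamma(b):=-E(Q_b)=(4S^2+o(1))\,|b|^{-1}e^{-2\pi/|b|},\qquad|\sigma_b|\lesssim|b|\Gamma(b).
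\end{equation}
\end{proposition}

We put $e_1=(R_1,\Lambda Q)=(L_-R_1,R_1)>0$.

\subsection{Modulation decomposition near the ground state}
Let $u$ be as in Theorem \ref{thm:main}. The letter $\delta$ denotes positive quantities that tend to zero with $\alpha^*$. By concentration compactness and the uniqueness of $Q$, each $u(t)$ is $\delta$-close to $Q$ in $H^{1/2}$ up to scaling, phase and translation. See \cite[Appendix A.1]{P}, where evenness serves only to discard the translation. We write
\[
u(t,x)=\frac{e^{i\gamma}}{\lambda^{1/2}}\,v\Big(s,\frac{x-x_0}\lambda\Big),\qquad v=Q_b+\ep,\qquad\frac{ds}{dt}=\frac1\lambda,
\]
and choose the time-dependent parameters $b,\lambda,\gamma,x_0$ so that
\begin{equation}\label{eq:orth}
(\ep,i\Lambda P_b)=(\ep,\Lambda Q)=(\ep,i\Lambda^2Q)=(\ep,Q')=0 .
\end{equation}
The pairings of $iR_1,\Lambda Q,iQ,Q'$ with $i\Lambda Q,\Lambda Q,i\Lambda^2Q,Q'$ form an invertible triangular matrix, and $\zeta_b$ has a small Lipschitz constant. The contraction principle therefore gives locally unique parameters. They are locally Lipschitz in time because $u\in C^1_tH^{-1/2}$. Differential relations below hold for almost every $s$.

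We abbreviate $U=Q_b$, $P=P_b$, $\zeta=\zeta_b$, $\sigma=\sigma_b$ and $\Gamma=\Gamma(b)$, and set
\begin{gather*}
\eta=\|\ep\|_{\mathcal H}+\Gamma,\qquad h=\lambda|E_0|=-E(v),\qquad\NL=F(v)-F(U)-F'(U)\ep,\\
\ell=\frac{\lambda_s}\lambda+b,\qquad\omega=\gamma_s-1,\qquad p=\frac{(x_0)_s}\lambda,\qquad\mathcal M=\ell\Lambda-i\omega+p\partial_y .
\end{gather*}
Since $\ep+\zeta$ is small in $H^{1/2}$, we have $|b|+\eta+h+\|\ep\|_{L^{2,\infty}}\le\delta$. The equation for $v$ is $v_s=-iE'(v)+(\mathcal M-i-b\Lambda)v$. By \eqref{eq:Qb},
\begin{equation}\label{eq:ep}
\ep_s+U_s=-i\big(E''(U)+1-ib\Lambda\big)\ep+i\NL+\mathcal M(U+\ep)-\sigma W,
\end{equation}
where $U_s=b_s\,(iR_1+O_{\mathcal Y}(|b|))$.

\begin{lemma}\label{lem:basic}
We have $\|\ep\|_4^2\le\delta\eta$ and $\|\ep\zeta\|_2+\|\ep\Lambda\zeta\|_2\lesssim b^{98}\eta$. Moreover,
\[
|(\NL,f)|\lesssim\eta\|f\ep\|_2,\qquad|(E''(U)f,\ep)|+\int\jy^{-1}|f||\ep|\lesssim\|f\|_{\mathcal Y}\,\eta .
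\]
Replacing $U$ by $P$ changes $(E'(U),\ep)$ by $O(b^{100}\eta)$, and changes $(E''(U)f,\ep)$ by $O(b^{100}\|f\|_{\mathcal Y}\eta)$.
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:GN}. For $b\neq0$, split at $R=e^{20/|b|}$. Then \eqref{eq:hardy} and Cauchy--Schwarz give
\[
\int\jy^{-1}|\ep|^2\lesssim\eta^2\log^3R+R^{-1/2}\|\ep\|_4^2\lesssim|b|^{-3}\eta^2,
\]
because $R^{-1/2}\le\Gamma\le\eta$. With \eqref{eq:zeta}, this proves the second bound and $\|U\ep\|_2\lesssim\eta$. The bound on $\NL$ follows from $|\NL|\lesssim|U||\ep|^2+|\ep|^3$. Next,
\[
\int\jy^{-1}|f||\ep|\le\|\jy^{-1/3}\|_4\,\|f\|_4\,\|\jy^{-2/3}\ep\|_2 .
\]
The remaining claims follow, since $|U|+|P|\lesssim\jy^{-1/2}$.
\end{proof}

\begin{lemma}[Modulation estimates]
We have
\begin{gather}
|b_s|+|\ell|+|\omega|+|p|\lesssim\eta,\qquad p=-\frac{(\ep_2,L_-Q')}{\|Q'\|_2^2}+O(\delta\eta),\label{eq:mod}\\
e_1\ell=\partial_s(\ep,R_1)+O(\eta^2+b^2).\label{eq:ell}
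\end{gather}
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:orth} and insert \eqref{eq:ep}. We obtain a linear system for $(b_s,\ell,\omega,p)$ with right-hand side $O(\eta)$. Up to signs, its matrix is $\delta$-close to the triangular matrix above. Its last row reads $0=(\ep_2,L_-Q')+p\|Q'\|_2^2+O(\delta\eta)$. This proves \eqref{eq:mod}. Pairing \eqref{eq:ep} with $R_1$ gives
\[
\partial_s(\ep,R_1)=(\ep,i\Lambda Q)+e_1\ell+O(|b|\eta+\eta^2),
\]
and $(\ep,i\Lambda Q)=O(|b|\eta)$ by \eqref{eq:orth}.
\end{proof}

The time $s$ runs over all of $[0,\infty)$. Otherwise $|\lambda_s/\lambda|\lesssim1$ would keep $\lambda$ and $1/\lambda$ bounded. Then $T$ would be finite and $u$ would stay bounded in $H^{1/2}$, which is impossible.

\subsection{The local virial identity}
Define
\[
\mathcal R=E(v)-E(U)-(E'(U),\ep),\qquad
\mathcal K=\mathcal R+(\NL,\Lambda U)-p\,(\ep,i(\Lambda Q)').
\]
Conservation of energy takes the form
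\begin{equation}\label{eq:energy}
(E'(U),\ep)=\Gamma-h-\mathcal R .
\end{equation}

\begin{proposition}[Local virial identity]
We have
\begin{gather}
c\eta^2-C(h+\Gamma)^2\le\mathcal K\le C\eta^2,\label{eq:K}\\
\big(e_1+O(|b|+\eta)\big)\,b_s=h-\Gamma+\mathcal K+O\big(|b|\eta^2+b^{100}\eta+|b|\Gamma\big).\label{eq:virial}
\end{gather}
In particular,
\begin{equation}\label{eq:virial2}
b_s\ge c(\eta^2+h)-Cb^{100}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:basic},
\begin{equation}\label{eq:R}
\mathcal R=\tfrac12(E''(Q)\ep,\ep)+O(\delta\eta^2),\qquad(\NL,\Lambda U)=\int Q\Lambda Q\,(3\ep_1^2+\ep_2^2)+O(\delta\eta^2).
\end{equation}
With \eqref{eq:mod}, this gives $\mathcal K=\frac12\widetilde{\mathbf H}(\ep)+O(\delta\eta^2)$, and so $|\mathcal K|\lesssim\eta^2$. Since $E'(Q)=-Q$, \eqref{eq:energy} yields
\begin{equation}\label{eq:epQ}
|(\ep,Q)|\lesssim h+\Gamma+\delta\eta .
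\end{equation}
Now \eqref{eq:K} follows from Theorem \ref{thm:coer} and \eqref{eq:orth}.

Next, pair \eqref{eq:ep} with $i\Lambda P$. By \eqref{eq:orth}, the left side is $(e_1+O(|b|+\eta))b_s$. By \eqref{eq:sym},
\[
(E''(P)+1-ib\Lambda)\Lambda P=E'(P)+\Lambda\Psi_b .
\]
So the linear term contributes $-(E'(U),\ep)+O(b^{100}\eta)$, which we evaluate by \eqref{eq:energy}. The nonlinear term contributes $(\NL,\Lambda U)+O(b^{98}\eta^2)$. Since $P$ is even, $(\mathcal MP,i\Lambda P)=0$, and hence $(\mathcal MU,i\Lambda P)=O(b^{100}\eta)$. Finally, \eqref{eq:orth} gives
\begin{equation}\label{eq:Mep}
(\mathcal M\ep,i\Lambda P)=-p\,(\ep,i(\Lambda Q)')+O(|b|\eta^2).
\end{equation}
The sum of these terms is \eqref{eq:virial}.
\end{proof}

\begin{lemma}\label{lem:entry}
There is a time $s_1$ such that $b>0$ on $[s_1,\infty)$ and $\eta^2+h\le b^{60}$ at $s_1$.
\end{lemma}

\begin{proof}
Suppose that $b<0$ for all $s$. By \eqref{eq:virial2}, $\int_0^s(\eta^2+h)\lesssim1+\int_0^sb^2$. Then \eqref{eq:ell} gives
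\[
\log\frac{h(s)}{h(0)}=\int_0^s(\ell-b)\ge\frac12\int_0^s|b|-C .
\]
Since $h\le\delta$, we get $\int_0^\infty|b|<\infty$, and hence $\int_0^\infty h<\infty$. But the same inequality shows that $\inf h>0$, a contradiction.

So $b\ge0$ at some time. By \eqref{eq:virial2}, $b$ increases strictly near each of its zeros, so it is positive afterwards. If $\eta^2+h>b^{60}$ at all later times, then $b_s\ge cb^{60}$. This is impossible because $b$ is bounded.
\end{proof}

\subsection{Damping of the remainder}
For $b>0$, set
\[
\rho=b^{-7},\qquad\psi=\frac{\rho^2}{\rho^2+y^2},\qquad\mathcal G=2\mathcal R+\int\psi|\ep|^2+h .
\]

\begin{proposition}[Damping estimate]\label{prop:damp}
On any time interval where
\begin{equation}\label{eq:regime}
b>0,\qquad\eta^2+h\le b^{40},
\end{equation}
we have $|b_s|\lesssim b^{40}$ and
\begin{gather}
c(\eta^2+h)-C\Gamma^2\le\mathcal G\le Cb^{-14}(\eta^2+h),\label{eq:Gsize}\\
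\mathcal G_s\le-b^{16}\max(\mathcal G,0)+Cb^{-1}\Gamma^2.\label{eq:Gdecay}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:virial},
\begin{equation}\label{eq:bs}
|b_s|\lesssim\eta^2+h+\Gamma+b^{100}\eta\lesssim b^{40}.
\end{equation}

\textbf{Step 1: size of $\mathcal G$.} The upper bound follows from $\psi\le\rho^2\jy^{-2}$. For the lower bound, by \eqref{eq:R} and \eqref{eq:epQ} it is enough to prove
\[
(E''(Q)f,f)+\int\psi|f|^2\ge c\|f\|_{\mathcal H}^2-C(f,Q)^2
\]
for large $\rho$ and $f\perp\Lambda Q,Q',i\Lambda^2Q$. If this fails, there are $\rho_n\to\infty$ and $f_n$ with $\|f_n\|_{\mathcal H}=1$ and $(f_n,Q)\to0$, for which the left side is at most $o(1)$. By \eqref{eq:hardy} and Rellich's theorem, a subsequence converges in $L^2(\jy^{-2}dy)$. By lower semicontinuity, the limit $f$ lies in $H^{1/2}$ and $((E''(Q)+1)f,f)\le0$. So $f=0$ by \eqref{eq:Lpos}. The potential terms then tend to zero, which forces $\|f_n\|_{\mathcal H}\to0$. This is a contradiction.

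\textbf{Step 2: two identities.} Since $E(v)=\lambda E_0$,
\[
\mathcal R_s=(\ell-b)E(v)-(E'(U),v_s)-(E''(U)U_s,\ep).
\]
No regularity beyond $H^{1/2}$ is needed here, because $E'(U)\in H^1$ and $\Lambda E'(U)\in L^2$. Insert the equation for $v$. By \eqref{eq:Qb}, the Hamiltonian part gives
\[
-(iE'(U),E'(v)-E'(U))=(iU+b\Lambda U-\sigma W,\ E''(U)\ep-\NL).
\]
For the other part, use \eqref{eq:sym} with $\mathcal A=\mathcal M-i-b\Lambda$. The result is
\begin{equation}\label{eq:Rs}
\mathcal R_s=(\ell-b)\mathcal R-(\NL,iU+b\Lambda U)+(E''(U)(\mathcal MU-U_s),\ep)+O(\Gamma\eta).
\end{equation}

Let $\mathcal F=-\int y\psi'|\ep|^2=2\int\psi(1-\psi)|\ep|^2$. We pair \eqref{eq:ep} with $\psi\ep$, which is allowed since $\psi^{1/2}\ep\in H^{1/2}$ and $\psi^{1/2}\ep_s\in H^{-1/2}$. We use $\psi_s=7(b_s/b)y\psi'$ and the pointwise identity $\Re[\bar\ep\,i(F(v)-F(U))]=\Re[\overline{iU}\,\NL]$. This gives
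\begin{equation}\label{eq:mass}
\begin{aligned}
\frac12\partial_s\int\psi|\ep|^2={}&-\frac12\Big(b-\ell+\frac{7b_s}b\Big)\mathcal F+(\NL,i\psi U)+(\psi(\mathcal MU-U_s),\ep)\\
&-(\psi\ep,i|D|\ep)-\frac p2\int\psi'|\ep|^2+O(\Gamma\eta).
\end{aligned}
\end{equation}

\textbf{Step 3: localization errors.} Splitting at $|y|=\rho^{2/3}$ and using \eqref{eq:hardy}, we find
\[
\rho^{-1}\int\psi|\ep|^2\lesssim\rho^{-1/3}\big(\eta^2\log^2\rho+\mathcal F\big).
\]
One has $|\psi'|\le\psi/\rho$ and $\int\frac{(\psi(y)-\psi(z))^2}{(y-z)^2}dz\lesssim\psi(y)/\rho$. The double-integral formula for the $\Hd$ pairing gives
\[
|(\psi\ep,i|D|\ep)|\lesssim\iint\frac{|\psi(y)-\psi(z)|\,|\ep(y)|\,|\ep(y)-\ep(z)|}{(y-z)^2}\,dy\,dz\lesssim\eta\Big(\rho^{-1}\int\psi|\ep|^2\Big)^{1/2}.
\]
Since $\rho^{-1/6}\log\rho\le\delta b$, the first two terms on the second line of \eqref{eq:mass} are $O(\delta b(\eta^2+\mathcal F))$. Also, $1-\psi\le|y|/\rho$ and Lemma \ref{lem:basic} give $|(\NL,i(1-\psi)U)|\lesssim b^7\eta^2$.

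\textbf{Step 4: modulation terms.} We use Lemma \ref{lem:basic} with $\psi\le\rho\jy^{-1}$ and $1-\psi\le(|y|/\rho)^{1/2}$. It gives $((E''(U)+\psi)U_s,\ep)=O(|b_s|\eta)$ and
\[
((E''(U)+\psi)\mathcal MU,\ep)=((E''(P)+1)\mathcal MP,\ep)+O(b^3\eta^2).
\]
By \eqref{eq:sym}, $(E''(P)+1)\mathcal MP=\ell E'(P)+\mathcal M(ib\Lambda P+\Psi_b)$. By \eqref{eq:energy} and \eqref{eq:Mep}, the last display therefore equals
\[
\ell(\Gamma-h-\mathcal R)+bp\,(\ep,i(\Lambda Q)')+O(b^2\eta^2).
\]

\textbf{Step 5: conclusion.} Add \eqref{eq:Rs} and \eqref{eq:mass}. The terms $\ell\mathcal R$ cancel. Using \eqref{eq:bs}, we obtain
\[
\partial_s\Big(\mathcal R+\frac12\int\psi|\ep|^2\Big)=-b\mathcal K-\frac b2\mathcal F+O\big(\delta b(\eta^2+\mathcal F)+\eta(h+\Gamma)\big).
\]
Moreover, $h_s=(\ell-b)h\le-bh/2$ and $b^{-1}h^2\le b^{39}h$. So \eqref{eq:K} and Young's inequality give $\mathcal G_s\le-cb(\eta^2+h)+Cb^{-1}\Gamma^2$. With \eqref{eq:Gsize}, this proves \eqref{eq:Gdecay}.
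\end{proof}

\subsection{Finite-time blow-up and the exact rate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: trapping.} Let $s_1$ be given by Lemma \ref{lem:entry}, so that $\mathcal G\lesssim b^{46}$ at $s_1$. Consider the maximal interval starting at $s_1$ on which \eqref{eq:regime} holds. By Proposition \ref{prop:damp}, the ratio $\mathcal G/b^{41}$ decreases wherever it exceeds $\frac12$. Hence $\mathcal G\le b^{41}$, and $\eta^2+h\lesssim b^{41}$ by \eqref{eq:Gsize}. This improves \eqref{eq:regime}, so the interval is $[s_1,\infty)$.

\textbf{Step 2: the equation for $b$.} Let $J=b^{20}e^{4\pi/b}\mathcal G$. Wherever $J\ge1$, \eqref{eq:Gdecay} and \eqref{eq:Gamma} give
\[
J_s\le(Cb^{38}-b^{16})J+Cb^{17}\le-\tfrac12b^{16}J .
\]
From $|b_s|\lesssim b^{40}$ we get $b\gtrsim s^{-1/39}$ for large $s$, so $\int^\infty b^{16}ds=\infty$. Therefore $J\le1$ for all large $s$. By \eqref{eq:Gsize},
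\[
\eta^2+h\lesssim b^{-18}\Gamma^2 .
\]
Inserting this in \eqref{eq:virial} gives $e_1b_s=-(1+O(b))\Gamma(b)$. In particular, $b$ eventually decreases to $0$.

\textbf{Step 3: integration.} In this step $f\simeq g$ means $f/g\to1$. Let $\kappa=8\pi S^2/e_1$. By \eqref{eq:Gamma}, $\partial_s(b^3e^{2\pi/b})\to\kappa$. Hence
\[
b^3e^{2\pi/b}\simeq\kappa s,\qquad b\simeq\frac{2\pi}{\log s},\qquad-\log\lambda\simeq\int^sb\simeq sb .
\]
So $T=\int_0^\infty\lambda\,ds<\infty$ and $\lambda/b\to0$. Integrating $-\partial_s(\lambda/b)=\lambda(1+O(b^{19}))$ over $[s,\infty)$ gives
\[
T-t=\frac\lambda b\,\big(1+O(b^{19})\big).
\]
Thus $|\log(T-t)|\simeq sb$ and $b^4e^{2\pi/b}\simeq\kappa|\log(T-t)|$. Taking logarithms, we get
\[
\frac{2\pi}b=\log|\log(T-t)|+4\log\log|\log(T-t)|+c_*+o(1),\qquad c_*=\log\frac{S^2}{2\pi^3e_1}.
\]
Since $v=Q+ibR_1+O_{\mathcal Y}(b^2)$, we have $\lambda\|u\|_\Hd^2=\|Q\|_2^2+O(b^2)$. This proves \eqref{eq:law}.

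Finally, $|dx_0/dt|=|p|\lesssim b^{20}$. So $x_0$ has a limit $x_*$, and $|x_0-x_*|=o(\lambda)$. The last claim follows because $\lambda\simeq\lambda_*$ and $v\to Q$ in $\mathcal Y$.
\end{proof}

\part{Coercivity of the virial form}\label{part:coer}

\section{The ground state in the complex plane}
Let $\Pi=\{\Re y>0,\ \Im y>0\}$ and
\[
g(y)=iQ'-|D|Q=-\frac1\pi\int_0^\infty\xi e^{i\xi y}\widehat Q(\xi)\,d\xi .
\]
The function $g$ is holomorphic and bounded in the upper half-plane. There $|g|\lesssim(1+|y|)^{-2}$, by the Phragm\'en--Lindel\"of principle. Its imaginary part is the Poisson extension of $Q'$, so it is negative in $\Pi$ and zero on the imaginary axis. On $\R$, the ground state equation reads
\begin{equation}\label{eq:ODE}
iQ'=Q^3-Q+g .
\end{equation}

\begin{proposition}\label{prop:complex}
The ground state extends holomorphically to $\Re y>0$, and $\Im Q<0$ in $\Pi$. Moreover:

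\textup{(i)} There is a positive measure $\mu$ on $(0,\infty)$ such that
\begin{equation}\label{eq:stieltjes}
Q(y)=\int\frac{\tau\,d\mu(\tau)}{\tau^2+y^2},\qquad\widehat Q(\xi)=\pi\int e^{-\tau|\xi|}d\mu(\tau).
\end{equation}

\textup{(ii)} $Q$ extends to a continuous injective map from $\overline\Pi\cup\{\infty\}$ to the Riemann sphere. It is finite except at one point $it_0$ with $t_0>0$, and it is $O(|y|^{-2})$ at infinity.

\textup{(iii)} The limit $S=-\lim_{t\to\infty}e^t\,\Im Q(it)$ exists, and $0<S<\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the open quadrant.} For $x\in\R$, solve
\[
w_t=w^3-w+g(x+it),\qquad w(x,0)=Q(x).
\]
The function $w_t-iw_x$ satisfies a homogeneous linear equation in $t$, and it vanishes at $t=0$ by \eqref{eq:ODE}. So $w$ is holomorphic in $x+it$ where it exists. Writing $w=a-im$, we have
\begin{equation}\label{eq:am}
a_t=(a^2-3m^2-1)a+\Re g,\qquad m_t=(3a^2-m^2-1)m-\Im g .
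\end{equation}
Fix $x>0$. Then $m>0$ for $t>0$. The function $Z=1/w$ has $\Im Z>0$ and satisfies $Z_t=-w+Z-gZ^2$. Using $\Im g<0$ once more, we get
\[
\partial_t\Im Z\ge(1-3|g||Z|)\,\Im Z .
\]
So $Z$ cannot tend to $0$ in finite time, and $w$ is global. This extends $Q$ to $\Pi$, and by reflection to $\Re y>0$. Along a segment $y=x+(i-1)\tau$ with $0\le\tau<x$, \eqref{eq:ODE} gives
\[
\partial_\tau|Q|\le-|Q|+\sqrt2\,(|Q|^3+|g|).
\]
Hence $Q=O(|y|^{-2})$ at infinity in $\Pi$.

The function $z\mapsto Q(\sqrt z)$ is holomorphic off $(-\infty,0]$, is positive on $(0,\infty)$, and maps the upper half-plane into the lower one. Any such function has the form $c_0+\int_{[0,\infty)}(z+r)^{-1}d\nu(r)$ with $c_0\ge0$ and $\nu\ge0$ \cite[Chapter 7]{SSV}. Since $Q(\infty)=0$ and $Q(0)<\infty$, this is \eqref{eq:stieltjes}. With \eqref{eq:numbers}, it follows that
\begin{equation}\label{eq:gbound}
|g(it)|=\int\frac{d\mu(\tau)}{(t+\tau)^2}\le\frac q{4t}<\frac1{2t}.
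\end{equation}

\textbf{Step 2: the branch point.} For $x=0$ the solution $w$ is real. Its lifespan $t_0$ is finite. Otherwise, by symmetry in $x$, $\Im Q$ would be a bounded harmonic function in the upper half-plane that vanishes on $\R$ but not in $\Pi$. By the Cauchy--Riemann equations, $w_t(0,t)=m_x(0,t)\ge0$. Being analytic, $w(0,t)$ increases strictly from $q$ to $+\infty$ on $[0,t_0)$.

Near $t_0$, the inverse of $t\mapsto Z$ solves the holomorphic equation
\[
\frac{dt}{dZ}=\frac{-Z}{1-Z^2+g(it)Z^3},\qquad t(0)=t_0 .
\]
So $2(t_0-t)=Z^2+O(Z^4)$, and $Z$ is a holomorphic function of $\sqrt{2(t_0-t)}$. By the identity theorem, near $it_0$ in $\Pi$,
\[
Q(y)=\big(2(t_0+iy)\big)^{-1/2}+O(|y-it_0|^{1/2}),
\]
and $1/Q$ is continuous there up to the boundary. The boundary value $Q(it)=a-im$ satisfies $a\to0$ and $m\to+\infty$ as $t\downarrow t_0$.

\textbf{Step 3: the cut.} We continue this boundary value for $t>t_0$ by \eqref{eq:am}, where now $\Im g=0$. Thus $m$ stays positive, and $(m^{-2})_t\le2m^{-2}+2$. This gives $m^2\ge(e^{2t}-1)^{-1}$. We claim that $|a|<\frac12$ throughout. At a first time where $|a|=\frac12$, \eqref{eq:gbound} would give
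\[
2t\,|a|_t<1-\frac{3t}4-\frac{3t}{e^{2t}-1}=1+\frac{3t}4-\frac32\,t\coth t .
\]
The right side is negative for $t\ge\frac43$. For $t\le\frac43$ we have $t\coth t\ge1+t^2/4$, so it is at most $-\frac12+\frac34t-\frac38t^2<0$. This proves the claim.

Consequently $m$ decreases strictly, and the solution exists for all $t>t_0$. By \eqref{eq:ODE} it extends holomorphically to a neighborhood of the half-line $i(t_0,\infty)$. It agrees with $Q$ to the right of this half-line, by the identity theorem. Since $(e^tm)_t=(3a^2-m^2)e^tm$ and $a^2+m^2=O(t^{-4})$, we obtain (iii).

\textbf{Step 4: univalence.} We have shown that $Q$ maps $[0,\infty]$ bijectively onto $[0,q]$, and $i[0,t_0]$ bijectively onto $[q,\infty]$. On $i(t_0,\infty)$ its imaginary part is negative and strictly monotone. Hence $1/(Q-i)$ is holomorphic in $\Pi$, continuous on $\overline\Pi\cup\{\infty\}$, and injective on the boundary. By the argument principle, it maps $\Pi$ conformally onto the interior of the image curve. This proves (ii).
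\end{proof}

\section{Coercivity in the odd sector}
Let $N_k=\||D|^{k/2}Q\|_2^2$, so that $N_0=N_1$.

\begin{lemma}\label{lem:Qbounds}
We have
\[
\kappa_0:=\sup_{y>0}yQ(y)\le0.46,\qquad N_2\ge2N_1,\qquad N_3\le10N_2,\qquad\|yQ'\|_\Hd^2\le\tfrac12N_1 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:stieltjes} and Cauchy--Schwarz, $1/Q$ is a concave function of $y^2$. It lies below its tangent at a point $y_0$ where $yQ$ is maximal. This says that $Q(y)\ge2\kappa_0y_0/(y_0^2+y^2)$. Hence
\[
0.301\ge\int y^2Q^3\ge8\kappa_0^3\int\frac{y^2\,dy}{(1+y^2)^3}=\pi\kappa_0^3,
\]
while $\pi(0.46)^3>0.305$.

Next, $N_k=\pi k!\iint(\tau+\tau')^{-k-1}d\mu\,d\mu$. So $N_1^2\le\frac12N_0N_2$, which is the second bound. Differentiating the equation for $Q$ gives $N_2+N_3=3\int Q^2Q'^2\le3q^2N_2$, which implies the third. Finally,
\[
\|yQ'\|_\Hd^2=\pi\iint\Big(\frac{6\tau\tau'}{(\tau+\tau')^4}-\frac1{(\tau+\tau')^2}\Big)d\mu\,d\mu\le\frac12N_1 .\qedhere
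\]
\end{proof}

For a real odd function $f$, define $\alpha$ and $\beta\ge0$ by
\[
\alpha=N_1^{-1/2}(f,Q'),\qquad\alpha^2+\beta^2=\|f\|_\Hd^2 .
\]
Note that $f\mapsto\alpha$ is a functional of norm one on $\Hd$.

\begin{lemma}[Conformal transplantation]\label{lem:transplant}
Every real odd $f\in\Hd$ satisfies
\[
2\int|yQQ'|f^2\le\frac78\,\alpha^2+\frac{21}{64}\,\beta^2 .
\]
\end{lemma}

\begin{proof}
By density, assume that $f$ is a Schwartz function. Its harmonic extension $\Phi$ vanishes on the imaginary axis and at infinity, and $\|f\|_\Hd^2=2\int_\Pi|\nabla\Phi|^2$. By Proposition \ref{prop:complex}, $\Phi\circ Q^{-1}$ is defined on a Jordan domain in the lower half-plane. It vanishes on the boundary of that domain outside $(0,q)$. Extend it by zero to the lower half-plane, and pull it back to the upper half-disc by $z\mapsto\frac q2+\frac q4(z+z^{-1})$. These operations preserve the Dirichlet integral.

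The resulting function vanishes on the diameter. On the semicircle it equals
\[
\tilde f(\theta)=\sum_{k\ge1}f_k\sin k\theta,\qquad\text{where }\tilde f(\theta)=f(y),\quad Q(y)=\frac q2(1+\cos\theta),\quad y>0 .
\]
By the Dirichlet principle,
\begin{equation}\label{eq:dirichlet}
\pi\sum_{k\ge1}kf_k^2\le\|f\|_\Hd^2 .
\end{equation}
Changing variables gives $(f,Q')=-\frac{\pi q}2f_1$. So $\sqrt\pi f_1$ is a fixed multiple of $\alpha$. It is a functional of norm at most one by \eqref{eq:dirichlet}, and hence $\pi f_1^2\le\alpha^2$. The same change of variables gives
\[
2\int|yQQ'|f^2\le2\kappa_0q\int_0^\pi\tilde f^2\sin\theta\,d\theta,\qquad\kappa_0q\le0.874<\frac78 .
\]
Now use $\sin\theta\le\frac38+\frac23\sin^2\theta=\frac{17}{24}-\frac13\cos2\theta$. We obtain
\[
\frac2\pi\int_0^\pi\tilde f^2\sin\theta\,d\theta\le\frac{17}{24}\sum_{k\ge1}f_k^2+\frac16f_1^2-\frac13\sum_{k\ge1}f_kf_{k+2}\le f_1^2+\frac38\sum_{k\ge2}kf_k^2 .
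\]
The last step uses $\frac13|f_1f_3|\le\frac1{12}f_1^2+\frac13f_3^2$, and $\frac13|f_kf_{k+2}|\le\frac1{24}f_k^2+\frac23f_{k+2}^2$ for $k\ge2$. Therefore
\[
2\int|yQQ'|f^2\le\frac78\Big(\frac58\pi f_1^2+\frac38\|f\|_\Hd^2\Big)\le\frac78\Big(\alpha^2+\frac38\beta^2\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coer}]
The form $\widetilde{\mathbf H}$ does not couple even and odd functions, and it equals $\mathbf H$ on even ones. By Theorem \ref{thm:park} we may assume that $\ep$ is odd. For $f=\ep_1$ we have $\alpha=0$, and Lemma \ref{lem:transplant} gives
\[
\|\ep_1\|_\Hd^2+6\int yQQ'\ep_1^2\ge\frac1{64}\|\ep_1\|_\Hd^2 .
\]

Now let $f=\ep_2$. In the rest of the proof, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\Hd$. Let $\phi$ be the Hilbert transform of $f$, so that $(f,\chi')=\langle\phi,\chi\rangle$ for all $\chi$. The component of $\phi$ orthogonal to $Q$ has norm $\beta$. Put
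\[
r=N_1/N_2\le\tfrac12,\qquad A=r(1+|D|)Q,\qquad\tau=2(1+r).
\]
Since $L_-Q'=2Q^2Q'=\frac23(1+|D|)Q'$, the additional term in $\widetilde{\mathbf H}$ equals
\[
\frac4{3N_1}\langle\phi,A\rangle\langle\phi,\Lambda Q\rangle\ge-\frac1{3\tau N_1}\langle\phi,A-\tau\Lambda Q\rangle^2 .
\]
Here $A-\tau\Lambda Q=B-\tau yQ'$ with $B=r|D|Q-Q$. Both $B$ and $yQ'$ are orthogonal to $Q$. Moreover,
\[
\|B\|^2=r^2N_3-N_1\le(10r-1)N_1,\qquad\langle B,yQ'\rangle=r\,(Q',(yQ')')=\tfrac12N_1 .
\]
By Lemma \ref{lem:Qbounds}, $\|B-\tau yQ'\|^2\le(10r-1-\tau+\frac12\tau^2)N_1$. So the additional term is at least
\[
-\Big(\frac{10r-1}{6(1+r)}+\frac r3\Big)\beta^2\ge-\frac{11}{18}\beta^2 .
\]
With Lemma \ref{lem:transplant}, we conclude that
\[
\widetilde{\mathbf H}(i\ep_2)\ge\frac18\alpha^2+\Big(1-\frac{21}{64}-\frac{11}{18}\Big)\beta^2\ge\frac1{20}\|\ep_2\|^2 .
\]
This proves the theorem, since the norms of $\mathcal H$ and $\Hd$ are equivalent on odd functions.
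\end{proof}

\part{The radiating profile}\label{part:prof}
It remains to prove Proposition \ref{prop:profile}. We take $b>0$. The case $b<0$ follows by complex conjugation, and we set $\zeta_0=0$ and $\sigma_0=0$.

\section{Construction of the profile}

\begin{proof}[Proof of Proposition \ref{prop:profile} \textup{(i)} and \textup{(ii)}]
\textbf{Step 1: the polynomial part.} We recall the recursion of \cite{KLR,KKP2}. Suppose that the sum $P$ truncated at order $n-1$ satisfies
\[
E'(P)+P-ib\Lambda P=(ib)^nf_n+O(b^{n+1}).
\]
The left side is a polynomial in $ib$ with real coefficients in $\mathcal C$. To remove $f_n$, we solve $L_+R_n=-f_n$ if $n$ is even, and $L_-R_n=-f_n$ if $n$ is odd. The first equation is solvable among even functions. The second requires $(f_n,Q)=0$, which follows from the identity $(E'(P)+P-ib\Lambda P,iP)=0$. By Lemma \ref{lem:symbol}, $R_n\in\mathcal C$. Note that $f_1=-\Lambda Q$.

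\textbf{Step 2: the linear problem.} Let $G_0=(|D|+1)^{-1}$ and $\varphi(\xi)=\xi+\log\xi$. For even $f$, define the even function $G_bf$ by
\[
\widehat{G_bf}(\xi)=\frac ib\int_\xi^\infty(\xi\xi')^{-1/2}e^{i(\varphi(\xi)-\varphi(\xi'))/b}\,\widehat f(\xi')\,d\xi',\qquad\xi>0 .
\]
It solves $(|D|+1-ib\Lambda)G_bf=f$. It is the only even solution in the spaces $X^\alpha_k$, because the homogeneous solution $\xi^{-1/2}e^{i\varphi/b}$ decays too slowly. Taking absolute values gives
\begin{equation}\label{eq:Gb}
\|G_b\|_{X^0_k\to X^{1/2}_k}+\|G_b\|_{X^{3/5}_k\to X^{3/5}_k}\lesssim b^{-1}.
\end{equation}
From $G_b-G_0=ibG_0\Lambda G_0-b^2G_b(\Lambda G_0)^2$, we then get
\begin{equation}\label{eq:Gb2}
\|(G_b-G_0)f\|_{X^{1/2}_k}\lesssim b\sum_{j\le2}\|y^jf\|_{X^0_k}.
\end{equation}

Let $\alpha\in\{\frac12,\frac35\}$. For $\sigma\in\R$ and even $\zeta\in X^\alpha_k$ with $\Im\zeta(0)=0$, put
\[
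\mathcal T_b(\zeta,\sigma)=\zeta-G_bF'(P_b)\zeta+i\sigma G_bW .
\]
If $V$ is a product of two elements of $\mathcal C$ and $j\le2$, then $y^jV$ has a bounded and rapidly decreasing Fourier transform. So multiplication by $y^jV$ maps $X^\alpha_k$ to $X^0_k$. By \eqref{eq:Gb2}, $\mathcal T_b-\mathcal T_0=O(b)$ in operator norm.

The operator $G_0F'(Q)$ is compact. Indeed, it maps the unit ball to functions whose Fourier transforms are uniformly Lipschitz and $O(\langle\xi\rangle^{-k-1})$. So $\mathcal T_0$, as a map into the even part of $X^\alpha_k$, is Fredholm of index zero. If $\mathcal T_0(\zeta,\sigma)=0$, then $\zeta\in H^1$ and $(E''(Q)+1)\zeta=-i\sigma W$. Pairing with $iQ$ gives $\sigma=0$. Then $\zeta\in i\R Q$, and so $\zeta=0$. Hence $\mathcal T_b^{-1}$ exists and is uniformly bounded for small $b$.

\textbf{Step 3: the fixed point.} Equation \eqref{eq:Qb} is equivalent to
\[
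\mathcal T_b(\zeta,\sigma)=G_b\big[F(P_b+\zeta)-F(P_b)-F'(P_b)\zeta-\Psi_b\big].
\]
By \eqref{eq:tri} and \eqref{eq:Gb}, the contraction principle gives a solution with $\|\zeta_b\|_{X^{1/2}_7}+|\sigma_b|\lesssim b^{102}$. The equation
\[
ib\Lambda\zeta_b=(|D|+1)\zeta_b-F(Q_b)+F(P_b)+\Psi_b+i\sigma_bW
\]
gives $\|\Lambda\zeta_b\|_{X^{1/2}_6}\lesssim b^{101}$. Applying $\Lambda$ to it gives $\|\Lambda^2\zeta_b\|_{X^{1/2}_5}\lesssim b^{100}$.

After two integrations by parts, a dyadic block $|\xi|\sim\nu$ contributes $O(b^{100}\nu^{1/2}\langle\nu\rangle^{-4}\langle\nu y\rangle^{-2})$ to $\zeta_b(y)$. It contributes $\nu$ times as much to $\zeta_b'$ and $|D|\zeta_b$. Summing over $\nu$ proves \eqref{eq:zeta}.

Finally, let $b\le b'\le2b$ and subtract the two equations. We get $\mathcal T_b(\zeta_{b'}-\zeta_b,\sigma_{b'}-\sigma_b)=G_bf$. Here $f$ consists of $i(b'-b)\Lambda\zeta_{b'}$, $(F'(P_{b'})-F'(P_b))\zeta_{b'}$, $\Psi_b-\Psi_{b'}$ and the difference of the nonlinear terms. Thus
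\[
\|f\|_{X^{3/5}_6}\lesssim b^{101}|b'-b|+b^{102}\|\zeta_{b'}-\zeta_b\|_{X^{3/5}_6},
\]
and \eqref{eq:Gb} gives the Lipschitz bound.
\end{proof}

\section{The size of the radiation}
On the real line, \eqref{eq:Qb} and its conjugate say that $(U,V)=(Q_b,\overline{Q_b})$ solves
\begin{equation}\label{eq:system}
\begin{aligned}
i(1-by)U'+(1-\tfrac{ib}2)U&=U^2V+g_1,&g_1&=(i\partial_y-|D|)Q_b-i\sigma_bW,\\
i(1+by)V'+(1+\tfrac{ib}2)V&=V^2U+g_2,&g_2&=(i\partial_y-|D|)\overline{Q_b}+i\sigma_bW .
\end{aligned}
\end{equation}
We regard $g_1$ and $g_2$ as given. They extend holomorphically to the upper half-plane minus the point $i$, continuously up to $\R$. Since $Q_b$ is even,
\begin{equation}\label{eq:gsym}
\overline{g_2(it)}=g_1(it)\qquad(t>1).
\end{equation}
Let $\varpi(y)=|y|^{-1}(1+b|y|)^{1/2}$. By \eqref{eq:zeta} and the Phragm\'en--Lindel\"of principle, $|g_j|\lesssim\varpi/|y|$ for $|y|\ge2$, uniformly in $b$. Also $g_j\to g$ uniformly there as $b\to0$.

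The linear parts of \eqref{eq:system} have the solutions
\[
Y_1=(1-by)^{-\frac12-\frac ib},\qquad Y_2=(1+by)^{-\frac12+\frac ib},
\]
where $\arg(1-by)\in[-\pi,0]$ and $\arg(1+by)\in[0,\pi]$. Their moduli are
\begin{equation}\label{eq:moduli}
|Y_1|=|1-by|^{-1/2}e^{\arg(1-by)/b},\qquad|Y_2|=|1+by|^{-1/2}e^{-\arg(1+by)/b}.
\end{equation}

\begin{lemma}[Continuation to a quadrant]\label{lem:cont}
Let $\Omega=\{y\in\overline\Pi:\Re y+\Im y\ge A\}$, where $A>t_0$ is a large constant. For small $b$, the pair $(Q_b,\overline{Q_b})$ extends from $[A,\infty)$ to a solution of \eqref{eq:system} that is continuous on $\Omega$ and holomorphic inside. It satisfies $|U|+|V|\lesssim\varpi$, uniformly in $b$.
\end{lemma}

\begin{proof}
For $f$ continuous on the convex set $\Omega$ and holomorphic inside, define
\[
I_1f(y)=\int_{1/b}^y\frac{Y_1(y)}{Y_1(z)}\frac{f(z)\,dz}{i(1-bz)},\qquad
I_2f(y)=\int_{1/b}^y\frac{Y_2(y)}{Y_2(z)}\frac{f(z)\,dz}{i(1+bz)} .
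\]
These functions are again continuous on $\Omega$ and holomorphic inside. At the singular point $1/b$, this is seen from
\[
I_1f(y)=\frac ib\int_0^1\tau^{-\frac12+\frac ib}f\big(\tfrac1b+\tau(y-\tfrac1b)\big)\,d\tau .
\]
We claim that $|f|\le\varpi/|y|$ implies $|I_jf|\lesssim\varpi$, uniformly in $A$ and $b$. Put $x=\Re y+\Im y$. On the paths chosen below, $\arg(1-bz)$ is nonincreasing and $\arg(1+bz)$ is nondecreasing. So the exponential factors in $Y_j(y)/Y_j(z)$ are at most one.

If $x\le1/(2b)$, integrate along $\R$ from $1/b$ to $x$, and then along the segment $[x,y]$. Then
\[
|I_jf(y)|\lesssim\int|1-bz|^{-1/2}|z|^{-2}|dz|\lesssim|y|^{-1}.
\]
If $x>1/(2b)$, integrate along the segment $[1/b,y]$, whose length we call $d$. On it, $|z|\sim1/b+r$ with $r=|z-1/b|$. Hence
\begin{align*}
|I_1f(y)|&\lesssim(bd)^{-1/2}\int_0^dr^{-1/2}(r+1/b)^{-3/2}dr\lesssim\min\big(b,(b/d)^{1/2}\big)\lesssim\varpi(y),\\
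|I_2f(y)|&\lesssim|1+by|^{-1/2}\int|z|^{-2}|dz|\lesssim b\,|1+by|^{-1/2}\lesssim\varpi(y).
\end{align*}
This proves the claim.

Now consider the integral equations
\[
U=I_1(U^2V+g_1),\qquad V=\overline{Q_b(1/b)}\,\frac{Y_2}{Y_2(1/b)}+I_2(V^2U+g_2).
\]
The free term is $O(\varpi)$ since $Q_b(1/b)=O(b^2)$. Moreover $\varpi^3\le(2/A+b)\varpi/|y|$ on $\Omega$. So for a large fixed $C_0$, then $A$ large and $b$ small, the right sides define a contraction on $\{|U|+|V|\le C_0\varpi\}$.

The same contraction acts on continuous functions on $[A,\infty)$. There $(Q_b,\overline{Q_b})$ lies in the ball by \eqref{eq:zeta}. It is a fixed point, because $Q_b$ is bounded at $1/b$ while $Y_1$ is not. By uniqueness, it is the restriction of the fixed point on $\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile} \textup{(iii)}]
\textbf{Step 1: amplitudes at infinity.} For fixed $b$, the derivatives of $U/Y_1$ and $V/Y_2$ are $O(|y|^{-2})$ at infinity in $\Omega$. So these ratios have limits $C_1$ and $C_2$ that do not depend on the direction. On the real axis $|U|=|V|$, and $\arg(1-by)=-\pi$ for $y>1/b$. By \eqref{eq:moduli},
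\begin{equation}\label{eq:amp}
|C_2|=e^{-\pi/b}|C_1|,\qquad a_b:=\lim_{y\to+\infty}y|Q_b(y)|^2=b^{-1}e^{-2\pi/b}|C_1|^2 .
\end{equation}

\textbf{Step 2: the imaginary axis.} Let $\Delta(t)=U(it)-\overline{V(it)}$ for $t\ge A$. Subtract the conjugate of the second equation in \eqref{eq:system} from the first. The sources cancel by \eqref{eq:gsym}, and we are left with the homogeneous equation
\[
(1-ibt)\Delta_t+(1-\tfrac{ib}2)\Delta=(U+\bar V)V\Delta-\bar V^2\bar\Delta .
\]
Put $\Theta(t)=\Delta(t)/Y_1(it)$. By Lemma \ref{lem:cont},
\[
|\Theta_t|\lesssim\varpi^2|1-ibt|^{-1}|\Theta|\lesssim t^{-2}|\Theta|,
\]
uniformly in $b$. Since $Y_2(it)=\overline{Y_1(it)}$, we have $\Theta(\infty)=C_1-\overline{C_2}$. Therefore
\[
|C_1-\overline{C_2}|=|\Theta(t)|\,e^{O(1/t)}\qquad(t\ge A).
\]
Fix $t$ and let $b\to0$. The limiting system has the solution $(Q,Q)$ on $\Omega$, by \eqref{eq:ODE} and Proposition \ref{prop:complex}. Continuous dependence along the segment $[A,it]$ shows that $U(it)$ and $V(it)$ tend to $Q(it)$. Also $Y_1(it)\to e^{-t}$. So $|\Theta(t)|\to2e^t|\Im Q(it)|$.

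Now let $t\to\infty$. Proposition \ref{prop:complex}(iii) and \eqref{eq:amp} give $|C_1|\to2S$ as $b\to0$. Thus
\[
a_b=(4S^2+o(1))\,b^{-1}e^{-2\pi/b}.
\]

\textbf{Step 3: flux identities.} Pair \eqref{eq:Qb} with $iQ_b$ and with $\Lambda Q_b$ over $[-R,R]$, and let $R\to\infty$. We have $\Re\int_{-R}^R\overline{Q_b}\Lambda Q_b=R|Q_b(R)|^2\to a_b$. The integrals containing $E'(Q_b)$ converge absolutely by \eqref{eq:zeta}. Using \eqref{eq:sym}, we find
\[
\sigma_b\,(W,Q_b)=b\,a_b,\qquad E(Q_b)+a_b=-\sigma_b\,(iW,\Lambda Q_b).
\]
Since $(W,Q_b)\to(W,Q)>0$, this gives $\sigma_b=O(ba_b)$ and $\Gamma(b)=(1+O(b))a_b$. This proves \eqref{eq:Gamma}, and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} C. J. Amick and J. F. Toland, Uniqueness and related analytic properties for the Benjamin--Ono equation---a nonlinear Neumann problem in the plane, \emph{Acta Math.} 167 (1991).
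\bibitem{BMR} Y. Bahri, Y. Martel and P. Rapha\"el, Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, arXiv:1911.11457.
\bibitem{FL} R. L. Frank and E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, \emph{Acta Math.} 210 (2013).
\bibitem{KM} C. E. Kenig and Y. Martel, Asymptotic stability of solitons for the Benjamin--Ono equation, arXiv:0803.3683.
\bibitem{KKP1} T. Kim, S. Kwon and J. Park, Blow-up construction and instability for mass-critical half-wave equation with slightly superthreshold mass, arXiv:2508.07787.
\bibitem{KKP2} T. Kim, S. Kwon and J. Park, A log-log upper bound on blow-up rates for the mass-critical half-wave equation, arXiv:2607.28192.
\bibitem{KLR} J. Krieger, E. Lenzmann and P. Rapha\"el, Nondispersive solutions to the $L^2$-critical half-wave equation, \emph{Arch. Ration. Mech. Anal.} 209 (2013).
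\bibitem{KS} M. D. Kruskal and H. Segur, Asymptotics beyond all orders in a model of crystal growth, \emph{Stud. Appl. Math.} 85 (1991).
\bibitem{Lan} Y. Lan, Blow-up dynamics for $L^2$-critical fractional Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2022).
\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton, \emph{Acta Math.} 212 (2014).
\bibitem{MR1} F. Merle and P. Rapha\"el, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 161 (2005).
\bibitem{MR2} F. Merle and P. Rapha\"el, Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation, \emph{Geom. Funct. Anal.} 13 (2003).
\bibitem{MR3} F. Merle and P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, \emph{J. Amer. Math. Soc.} 19 (2006).
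\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, Stable self similar blow up dynamics for slightly $L^2$ supercritical NLS equations, arXiv:0907.4098.
\bibitem{ND} N. U. C. Nguyen and V. D. Dinh, Finite-time blow-up for the radial mass-critical fractional nonlinear Schr\"odinger equation, arXiv:2611.22003.
\bibitem{P} J. Park, Finite-time blow-up for the mass-critical half-wave equation with negative energy, arXiv:2607.28194.
\bibitem{Pe} G. Perelman, On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation, \emph{Ann. Henri Poincar\'e} 2 (2001).
\bibitem{SSV} R. L. Schilling, R. Song and Z. Vondra\v cek, \emph{Bernstein Functions: Theory and Applications}, 2nd ed., De Gruyter, 2012.
\bibitem{W} R. Weinstock, Inequalities for a classical eigenvalue problem, \emph{J. Rational Mech. Anal.} 3 (1954).
\end{thebibliography}

\end{document}
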